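\documentclass[oneside,reqno]{amsart}
\usepackage[totalheight=22 true cm, totalwidth=15 true cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tabularx,hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\RS}{\operatorname{RegSing}}
\newcommand{\dv}{\operatorname{div}}

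\title{Tame Galois groups and the reconstruction of function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A one-variable function field over an uncountable algebraically closed field of positive characteristic is determined by the Galois group of its maximal tamely ramified extension. More precisely, every isomorphism between two such groups comes from a unique isomorphism of fields. In characteristic two this holds over every algebraically closed field.
\end{abstract}

\maketitle

\section{Introduction}

Regular singular points of linear differential equations behave in many ways like tame branch points of covers in characteristic $p>0$ (\cite[Sec.~11.6]{vdPS}). The table below compares the Galois groups on the two sides. In it, $k$ is an algebraically closed field of characteristic $p$ and $S$ is a finite set of at least three points of the projective line.

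\bigskip
\noindent
\begin{tabularx}{\textwidth}{c|>{\centering\arraybackslash}X|>{\centering\arraybackslash}X}
 & Differential equations over $\C(x)$ & Separable extensions of $k(x)$\\ \hline
1 & All equations: a free proalgebraic group of rank $|\C|$ (\cite{BHHW}). & All extensions: a free profinite group of rank $|k|$ (\cite{Har,Pop95}).\\ \hline
2 & Regular singular equations with singularities in $S$: a free proalgebraic group on $|S|-1$ generators. & Tame extensions branched inside $S$: the group is not free. For $k=\overline{\F}_p$ it determines the scheme $\PP^1\smallsetminus S$ (\cite{Tam03}).\\ \hline
3 & All regular singular equations: a free proalgebraic group of rank $|\C|$ (\cite{Wib}). & ?
\end{tabularx}
\bigskip

The left entry in row 3 is Wibmer's differential version of Douady's theorem \cite{Dou}. Bell and Wibmer \cite{BW} have proved its counterpart over countable algebraically closed fields of characteristic zero. This article is about the right entry.

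For a one-variable function field $K$ over $k$, let $K^t$ be the maximal extension of $K$ that is tamely ramified at every point, and put $G_K^t=\Gal(K^t/K)$. By the theorem of Harbater and Pop, the absolute Galois group of $K$ depends only on the cardinality of $k$. We show that its quotient $G_K^t$ determines the field.

\begin{theoremA}[Theorem \ref{theo: main}]
Let $K_1$ and $K_2$ be one-variable function fields over algebraically closed fields $k_1$ and $k_2$ of positive characteristic. Assume that $k_1$ is uncountable or has characteristic two. For every isomorphism $\sigma\colon G^t_{K_1}\to G^t_{K_2}$ of profinite groups there is a unique isomorphism of fields $\tau\colon K_1^t\to K_2^t$ with $\tau(K_1)=K_2$ and $\sigma(\rho)=\tau\rho\tau^{-1}$ for all $\rho\in G^t_{K_1}$.
\end{theoremA}

No compatibility with inertia groups is assumed, and the constant fields are not identified in advance. For example, if $k$ is uncountable, then
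$$\Out\big(G^t_{k(x)}\big)\simeq \operatorname{PGL}_2(k)\rtimes\Aut(k).$$
Under the same hypothesis on the constants, the differential Galois group of all regular singular (iterative) differential equations over $K$ determines $K$ (Corollary~\ref{cor: differential}). This is the opposite of the behavior found in \cite{Wib}. We also obtain a version for constant fields that are not algebraically closed (Corollary~\ref{cor: arithmetic}). Our proof does not cover countable fields of odd characteristic; see Section~\ref{subsec: open}.

Theorem A has the form of Uchida's theorem \cite{Uch} on function fields over finite fields; see also \cite{ST}. Over algebraically closed fields, such theorems belong to Bogomolov's program, which requires transcendence degree at least two (\cite{BT,Pop12}; a general result is announced in \cite{OAI}). The known birational results in transcendence degree one use additional data. L\"udtke \cite{Lud} uses the automorphism group of an algebraic closure of $K$. Bogomolov, Korotiaev and Tschinkel \cite{BKT} use the inertia groups, and Zilber \cite{Zil} uses the points of the curve inside its abstract Jacobian.

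The discovery that geometric fundamental groups in characteristic $p$ depend strongly on the curve is due to Tamagawa, Raynaud, Pop and Sa\"idi (\cite{Tam03,Tam04,Ray02,PS}). They treat finitely many branch points, and their reconstruction and finiteness theorems concern curves over $\overline{\F}_p$. Our basic tools are theirs: generalized Hasse--Witt invariants, Raynaud's theta divisor \cite{Ray82}, and its ramified version from \cite{Tam03}. Generalized Hasse--Witt invariants have been studied by degeneration in \cite{Bou} and \cite{Yan}. In particular, Bouw \cite{Bou} treats cyclic covers whose degree divides $p+1$.

One cannot get from row 2 to row 3 by passing to the limit. An abstract isomorphism has no evident reason to respect the quotients with finitely many branch points. Tamagawa finds the inertia groups by counting the cusps of each cover, and here all these numbers are infinite. Moreover, the maximal prime-to-$p$ quotient of $G_K^t$ is free, so Brauer groups and commuting elements cannot be used to detect valuations.

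We work instead with one numerical function. For a character $\chi$ of $G_K^t$ of order dividing $p+1$, let $\gamma(\chi)=\dim H^1(G_K^t,\F_{p^2}(\chi))$. If $K$ has genus $g$ and $\chi$ is nontrivial with $n$ branch points, then $\gamma(\chi)\le g-1+n/2$. We show that equality holds when the branch points lie Zariski close to a configuration in which they cancel in pairs. Uncountability provides enough such characters to prove that $\sigma$ preserves $n$, and this recovers the points of the curve. An exact criterion for equality then recovers linear equivalence. As in \cite{BT}, the addition of $K$ comes from the fundamental theorem of projective geometry.

\medskip

The article is organized as follows. Section \ref{sec: prelim} fixes notation and recalls Raynaud's theorem. Section~\ref{sec: ordinary} determines when $\gamma$ attains its upper bound. In Section \ref{sec: points} we recover points and principal divisors from $\gamma$, and in Section \ref{sec: main} we prove Theorem A.

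\section{Preliminaries and Notation}\label{sec: prelim}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and
$$N=p+1.$$
We let $K$ be a one-variable function field over $k$, with smooth projective curve $X$ of genus $g$ and Jacobian $J=\Pic^0(X)$. A point is a closed point. We identify a reduced effective divisor with its support. Homomorphisms and cohomology of profinite groups are continuous.

Every line bundle is a quotient of two very ample ones. Bertini's theorem therefore gives the following.

\begin{lemma}\label{lemma: moving}
Let $T$ be a finite set of points. Every line bundle on $X$ is isomorphic to $\OO(A-A')$, where $A$ and $A'$ are reduced, of arbitrarily large degree, and disjoint from each other and from $T$. \qed
\end{lemma}

\subsection{Tame Galois groups and Kummer classes}

Let $G=G^t_K$. If $K'/K$ is a finite subextension of $K^t/K$, then $\Gal(K^t/K')=G^t_{K'}$. A tame cyclic extension of degree $p$ is unramified, so $\Hom(G,\Z/p)=H^1_{\text{\'et}}(X,\Z/p)$ is finite. For a prime $\ell\ne p$ the group $\Hom(G,\Z/\ell)\cong K^\times/K^{\times\ell}$ is infinite. Thus $G$ determines $p$.

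The subfield $\F_{p^2}$ of $k$ contains $\mu_N$. We put
$$E=E(K)=K^\times/K^{\times N}=\Hom(G,\mu_N)$$
and write this group additively. For $\chi\in E$ let
$$\gamma(\chi)=\dim_{\F_{p^2}}H^1\big(G,\F_{p^2}(\chi)\big).$$
The Frobenius automorphism of $\F_{p^2}$ inverts $\mu_N$. Hence $\gamma(-\chi)=\gamma(\chi)$.

Let $\chi$ be the class $[f]$ of $f\in K^\times$, and write
\begin{equation}\label{eq: divisor}
\dv f=\sum_{P\in S}b_PP-NZ,\qquad 1\le b_P\le p.
\end{equation}
We call $S$ the \emph{support}, $n(\chi)=|S|$ the \emph{weight}, and the $b_P$ the \emph{exponents} of $\chi$. We denote by $\dv\chi$ the divisor $\sum b_PP$ taken modulo $N$, and we put
$$s(\chi)=\deg Z=\frac1N\sum_{P\in S} b_P,\qquad L_\chi=\OO(-Z),\qquad D_\chi=\sum_{P\in S}(b_P-1)P.$$

To give $\chi$ is the same as to give its support, its exponents, and the isomorphism class of a line bundle $L_\chi$ with $L_\chi^N\cong\OO(-\sum b_PP)$. Consequently, every divisor modulo $N$ of degree zero modulo $N$ is the divisor of exactly $N^{2g}$ classes. In particular, only finitely many classes are supported in a given finite set. If $\chi$ and $\chi'$ have disjoint supports, then $L_{\chi+\chi'}\cong L_\chi\otimes L_{\chi'}$ and $D_{\chi+\chi'}=D_\chi+D_{\chi'}$.

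A class $z\in E$ is \emph{simple} if $\dv z=A'-A$, where $A$ and $A'$ are disjoint reduced divisors of the same degree (possibly zero). We then put $M_z=L_z(A)\in J$, so that $M_z^N\cong\OO(A-A')$. By Lemma \ref{lemma: moving}, every element of $J$ equals $M_z$ for a simple $z$ of arbitrarily large weight. By \eqref{eq: divisor}, $M_z$ is trivial if and only if $z$ is represented by a function whose divisor is exactly $A'-A$.

\subsection{The bundles of Raynaud and Tamagawa}

Let $F\colon X\to X$ be the absolute Frobenius. For an effective divisor $D$ put $B_D=F_*\OO(D)/\OO$, and let $B=B_0$. For a line bundle $L$ we have an exact sequence
\begin{equation}\label{eq: sequence}
0\to L\to F_*\big(L^p(D)\big)\to B_D\otimes L\to0,
\end{equation}
in which the first map is the $p$-th power map. So $B_D\otimes L$ has Euler characteristic $\deg D+(p-1)\deg L$. A sheaf is \emph{acyclic} if both $H^0$ and $H^1$ vanish.

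\begin{theo}[{Raynaud, \cite[Thm.~4.1.1]{Ray82}}]
The closed subset $\Theta$ of $J$, consisting of all $M$ for which $B\otimes M$ is not acyclic, is different from $J$.
\end{theo}

For $g\le1$ this follows directly from \eqref{eq: sequence}. The set $\Theta_N=\{M^N\mid M\in\Theta\}$ is also closed and different from $J$.

Suppose that all coefficients of $D$ are at most $p-1$. Then $B_D$ is a locally free subsheaf of the constant sheaf $K/K^p$, on which $\OO$ acts through $p$-th powers. At a point with local parameter $t$, where $D$ has coefficient $d$, it has the basis
\begin{equation}\label{eq: basis}
t^i\qquad(-d\le i\le p-1-d,\ i\ne0).
\end{equation}
Comparing bases gives
\begin{equation}\label{eq: shift}
B_{D+(p-1)A}=B_D(A)\qquad\text{if $A$ is reduced and disjoint from $D$.}
\end{equation}

\begin{lemma}\label{lemma: duality}
Let $S$ be reduced and let $D,D'$ be effective with $D+D'=(p-1)S$. Then $B_D^\vee\otimes\Omega_X\cong B_{D'}(-S)$.
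\end{lemma}

\begin{proof}
Let $C$ be the Cartier operator. The formula $(u,v)\mapsto C(v\,du)$ defines an $\OO$-bilinear pairing on $K/K^p$. At a point of $S$ where $D$ has coefficient $d$, the sheaf $B_{D'}(-S)$ has the basis $t^j$ with $d+1\le j\le d+p$ and $j\ne p$. At a point outside $S$ it has the basis $t,\ldots,t^{p-1}$. In both cases these are the elements $t^{p-i}$, with $i$ as in \eqref{eq: basis}. For basis elements $t^i$ and $t^j$ we have $0<i+j<2p$. Thus $C(t^j\,dt^i)$ equals $i\,dt$ if $i+j=p$ and vanishes otherwise. So the pairing $B_D\times B_{D'}(-S)\to\Omega_X$ is perfect.
\end{proof}

\section{Ordinary Kummer classes}\label{sec: ordinary}

For $\chi\in E$ we put $\B_\chi=B_{D_\chi}\otimes L_\chi$. If $z$ is simple and its support is disjoint from that of $\chi$, then \eqref{eq: shift} gives
\begin{equation}\label{eq: twist}
\B_z\cong B\otimes M_z\qquad\text{and}\qquad\B_{\chi+z}\cong\B_\chi\otimes M_z.
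\end{equation}

\begin{defi}
A class $\chi\in E$ is \emph{ordinary} if $n(\chi)>0$ and $\gamma(\chi)=g-1+n(\chi)/2$.
\end{defi}

The next proposition explains the choice $N=p+1$. Two Frobenius maps enter into $\gamma(\chi)$, and for this modulus they are dual to each other.

\begin{prop}\label{prop: criterion}
Every nonzero $\chi\in E$ satisfies
\begin{equation}\label{eq: bound}
\gamma(\chi)\le g-1+s(\chi)\qquad\text{and}\qquad\gamma(\chi)\le g-1+n(\chi)/2.
\end{equation}
A class $\chi$ of positive weight is ordinary if and only if $\B_\chi$ is acyclic.
\end{prop}

\begin{proof}
We use the notation of \eqref{eq: divisor}, with $s=s(\chi)$ and $n=n(\chi)$. Let $y^N=f$, and let $\pi\colon Y\to X$ be the cover with function field $K(y)$. Its degree is prime to $p$. By inflation and restriction, $\gamma(\chi)=\gamma(-\chi)$ is the dimension of the $\chi$-eigenspace of $H^1_{\text{\'et}}(Y,\Z/p)\otimes k$. By Artin--Schreier theory, the latter space is the largest subspace of $H^1(Y,\OO_Y)$ on which Frobenius is bijective.

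The eigensheaves of $\pi_*\OO_Y$ for $\chi$ and $-\chi$ are $y\,\OO(-Z)$ and $y^{-1}\OO(Z-S)$. They are isomorphic to $L=L_\chi$ and $L'=L^{-1}(-S)$, of degrees $-s$ and $s-n$. Since $y^p=fy^{-1}$, the $p$-th power map identifies $L'$ with $L^p(D)$, where $D=D_\chi$. Likewise it identifies $L$ with $L'^p(D')$, where $D'=D_{-\chi}=(p-1)S-D$. Therefore $\gamma(\chi)$ is the stable rank of the composite
\begin{equation}\label{eq: two steps}
H^1(X,L)\longrightarrow H^1(X,L')\longrightarrow H^1(X,L).
\end{equation}
As $\chi\neq0$ and $H^0(Y,\OO_Y)=k$, the bundles $L$ and $L'$ have no nonzero sections. So $h^1(L)=g-1+s$ and $h^1(L')=g-1+n-s$. This proves \eqref{eq: bound}.

Equality holds in the second bound if and only if both maps in \eqref{eq: two steps} are bijective. By \eqref{eq: sequence}, this means that $B_D\otimes L$ and $B_{D'}\otimes L'$ are acyclic. These two bundles are Serre dual by Lemma~\ref{lemma: duality}, so one is acyclic if and only if the other is.
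\end{proof}

We produce ordinary classes by letting branch points collide.

\begin{lemma}\label{lemma: collision}
Let $s\ge1$ and let $b_1,\ldots,b_{2s}\in\{1,\ldots,p\}$ have sum $Ns$. There is an open subset $U$ of $X^{2s}$ with the following properties.
\begin{enumerate}[{\rm(i)}]
\item If $(Q_i)\in U$ has distinct coordinates, then every $\chi$ with $\dv\chi=\sum b_iQ_i$ is ordinary.
\item If $\sum(b_i-1)Q_i=(p-1)A$ with $A$ reduced, and $\OO(2A-\sum Q_i)\notin\Theta_N$, then $(Q_i)\in U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $Q=(Q_i)\in X^{2s}$ put $D(Q)=\sum(b_i-1)Q_i$. Its degree is $(p-1)s$. If $\deg L=-s$, then also $\deg L^p(D(Q))=-s$. Hence $B_{D(Q)}\otimes L$ is acyclic if and only if the $p$-linear map
$$H^1(X,L)\to H^1\big(X,L^p(D(Q))\big)$$
is bijective. Using a Poincar\'e bundle, we see that these maps are the fibres of a $p$-linear map between two vector bundles of rank $g-1+s$ on $X^{2s}\times\Pic^{-s}(X)$. So acyclicity is an open condition on $(Q,L)$.

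Let $U$ be the set of all $Q$ such that $B_{D(Q)}\otimes L$ is acyclic for every $L$ with $L^N\cong\OO(-\sum b_iQ_i)$. It is open because $\Pic^{-s}(X)$ is proper. Proposition \ref{prop: criterion} gives (i).

In the situation of (ii), we have $B_{D(Q)}\otimes L=B\otimes L(A)$ by \eqref{eq: shift}, and
$$L(A)^N\cong\OO\Big(NA-\sum b_iQ_i\Big)=\OO\Big(2A-\sum Q_i\Big).$$
Thus $L(A)\notin\Theta$, as required.
\end{proof}

The condition involving $\Theta_N$ can always be arranged by adding a bounded number of points. Let $M\in J$ and let $\Sigma$ be an infinite set of points. The difference map $X^{2g+2}\to J$ is surjective and $\Sigma^{2g+2}$ is dense. So there are distinct points $R_0,\ldots,R_g,R'_0,\ldots,R'_g\in\Sigma$ with
$$M\Big(\sum_j(R_j-R'_j)\Big)\notin\Theta_N.$$
We give each $R_j$ the exponent $p$ and each $R'_j$ the exponent $1$, and we call these points a \emph{padding} for $M$ in $\Sigma$. Suppose we append a padding to a tuple that is disjoint from it. In the notation of (ii), this adds $\sum R_j$ to $A$ and adds $\sum(R_j-R'_j)$ to $2A-\sum Q_i$.

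\medskip

We next show that ordinary classes detect whether $M_z$ is trivial.

\begin{lemma}\label{lemma: separation}
Let $M\in J$ be nontrivial and let $T$ be a finite set of points. There are a line bundle $L$ and a reduced divisor $D$ disjoint from $T$, such that exactly one of $B_D\otimes L$ and $B_D\otimes L\otimes M$ is acyclic.
\end{lemma}

\begin{proof}
Choose $s\ge1$ so large that $H^1(B\otimes L_1)=0$ for all line bundles $L_1$ of degree at least $s-2$. Fix $L$ of degree $-s$ and put $r=(p-1)s$. The differential identifies $B$ with the sheaf of locally exact forms in $F_*\Omega_X$. As $k$ is perfect, we obtain subspaces
$$W=H^0(B\otimes L^{-1})\subseteq H^0(\Omega_X\otimes L^{-p}),\qquad W'=H^0(B\otimes L^{-1}M^{-1})\subseteq H^0(\Omega_X\otimes L^{-p}M^{-p}),$$
both of dimension $r$.

Let $D$ be reduced of degree $r$. Lemma \ref{lemma: duality} with $S=D$ identifies $B_D^\vee\otimes\Omega_X$ with the sheaf of locally exact forms vanishing on $D$. The Euler characteristic of $B_D\otimes L$ is zero. By Serre duality, $B_D\otimes L$ is therefore acyclic if and only if no nonzero element of $W$ vanishes on $D$. The same holds for $B_D\otimes L\otimes M$ and $W'$.

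Suppose that the lemma is false. Then we have:
\begin{enumerate}
\item[$(*)$] If a nonzero element of $W$ vanishes on a finite set $Z$ disjoint from $T$, then so does a nonzero element of $W'$.
\end{enumerate}
Indeed, otherwise the evaluations at the points of $Z$ span the dual of $W'$. A subset $D\subseteq Z$ that gives a basis would then satisfy the lemma.

Let $p=2$. Then $B\otimes L^{-1}$ is a very ample line bundle, and a section vanishes at a point if and only if the corresponding form does. Choose a section with reduced divisor $Z$ disjoint from $T$. By $(*)$, the bundle $B\otimes L^{-1}M^{-1}(-Z)\cong M^{-1}$ has a nonzero section. This is a contradiction.

Let $p>2$. The bundle $B\otimes L^{-1}$ is globally generated, and the fibre of $B$ at a point has the basis $dt,t\,dt,\ldots,t^{p-2}dt$. So the forms in $W$ that vanish at a given point have codimension one, and those that vanish there twice have codimension two. It follows that a general $\omega\in W$ has a reduced divisor disjoint from $T$.

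By $(*)$, for such an $\omega$ there is a nonzero $h\in H^0(M^{-p})$ with $h\omega\in W'$. Since $\deg M=0$, the section $h$ is independent of $\omega$ up to a scalar. Hence $hW\subseteq W'$. Trivialize $L$ and $M$ at the generic point, so that $h\in K$. As $W$ spans $dK$ over $K^p$, we get $h\,dK\subseteq dK$. Thus $u\,dh=d(uh)-h\,du$ is exact for every $u\in K$. Not every form is exact, so $dh=0$. Therefore $h$ is the $p$-th power of a nonzero section of $M^{-1}$, which is again a contradiction.
\end{proof}

\begin{prop}\label{prop: principal}
Let $z\in E$ be simple. Then $M_z$ is trivial if and only if, for every $\chi$ of positive weight with support disjoint from that of $z$,
$$\chi\text{ is ordinary}\iff\chi+z\text{ is ordinary}.$$
\end{prop}

\begin{proof}
If $M_z$ is trivial, apply \eqref{eq: twist} and Proposition \ref{prop: criterion}.

Otherwise, let $T$ be the support of $z$ and take $L$ and $D$ from Lemma \ref{lemma: separation} for $M=M_z$. By Lemma \ref{lemma: moving}, write $L^N(2D)\cong\OO(A-A')$ with $A$ and $A'$ disjoint from $T\cup D$. Then $L(-A)^N\cong\OO(-2D-pA-A')$. So there is a class $\chi$ with exponents $2$, $p$, $1$ on $D$, $A$, $A'$ respectively, and with $L_\chi\cong L(-A)$. By \eqref{eq: shift} we have $\B_\chi\cong B_D\otimes L$. Hence exactly one of $\chi$ and $\chi+z$ is ordinary.
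\end{proof}

\section{Recovering points and principal divisors}\label{sec: points}

In this section $K_1/k_1$ and $K_2/k_2$ are two function fields of the same characteristic $p$. The objects attached to $K_i$ carry the index $i$.

\begin{defi}\label{defi: bounded}
A \emph{Hasse--Witt isomorphism} is a group isomorphism $\phi\colon E_1\to E_2$ with $\gamma(\phi\chi)=\gamma(\chi)$ for all $\chi$. It is \emph{bounded} if there are a point $P_0$ of $X_1$, an infinite set $\Sigma$ of points of $X_1$, and classes $e_P\in E_1$ with $\dv e_P=P-P_0$, such that $n(\phi e_P)$ is bounded for $P\in\Sigma$.
\end{defi}

If $k_1$ is uncountable, every Hasse--Witt isomorphism is bounded. Indeed, the function $P\mapsto n(\phi e_P)$ then takes some value infinitely often. This is the only use that we make of uncountability.

The following proposition is the main step of the proof.

\begin{prop}\label{prop: weights}
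Let $\phi$ be a bounded Hasse--Witt isomorphism. Then $g_1=g_2$ and $n(\phi\chi)=n(\chi)$ for all $\chi\in E_1$.
\end{prop}

\begin{proof}
Let $\Sigma$ and $e_P$ be as in Definition \ref{defi: bounded}. An infinite family of finite sets of bounded size has an infinite subfamily in which all pairwise intersections coincide. We apply this to the supports of the $\phi e_P$. After shrinking $\Sigma$, we may assume that
$$\dv\phi e_P=Z_0+\sum_{j=1}^m a_jQ_j(P)\qquad(P\in\Sigma).$$
Here $Z_0$, $m$ and $a_j\in\{1,\ldots,p\}$ do not depend on $P$, and the points $Q_j(P)$ are distinct for distinct pairs $(j,P)$. We have $m\ge1$, because only finitely many classes have divisor $Z_0$.

\medskip

\emph{Step 1: $m=1$.} Choose a padding $R_j,R'_j$ for the trivial bundle on $X_2$, and a class $\chi_0\in E_2$ with divisor $\sum(R'_j-R_j)$. Remove from $\Sigma$ the finitely many $P$ for which some $Q_j(P)$ belongs to the padding. Put $Q(P)=(Q_1(P),\ldots,Q_m(P))\in X_2^m$. The closure of $Q(\Sigma)$ has an irreducible component $V$ of positive dimension, and $Q(\Sigma)\cap V$ is dense in $V$.

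Fix $r\ge1$. To $(v_1,v'_1,\ldots,v_r,v'_r)\in V^{2r}$ we attach the tuple formed by the padding and by all coordinates of the $v_i$ and $v'_i$. The $j$-th coordinate of $v_i$ gets the exponent $a_j$, and the $j$-th coordinate of $v'_i$ gets the exponent $N-a_j$. Let $U$ be the open set that Lemma \ref{lemma: collision} provides for these exponents.

Suppose first that $v_i=v'_i=Q(P_i)$ with distinct $P_i\in\Sigma$. Since $(a_j-1)+(N-a_j-1)=p-1$, the tuple satisfies condition (ii) of Lemma \ref{lemma: collision}; only the padding contributes to $2A-\sum Q_i$. Hence the preimage of $U$ in the irreducible variety $V^{2r}$ is a nonempty open set. It therefore contains a point $(Q(P_1),Q(P'_1),\ldots,Q(P_r),Q(P'_r))$ with $2r$ distinct points $P_i,P'_i\in\Sigma$. By Lemma~\ref{lemma: collision}~(i), the class
$$\chi=\chi_0+\sum_{i=1}^r\phi(e_{P_i}-e_{P'_i})$$
is ordinary. So $\gamma(\chi)\ge rm$. On the other hand, \eqref{eq: bound} applied to $\phi^{-1}\chi$ gives
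$$\gamma(\chi)\le g_1-1+\tfrac12n(\phi^{-1}\chi_0)+r.$$
As $r$ is arbitrary, $m=1$.

It follows that
\begin{equation}\label{eq: generic weights}
n(\phi\eta)\le n(\eta)\qquad\text{whenever }\eta=\sum_{P\in\Sigma}c_Pe_P\text{ with }\sum c_P\equiv0\bmod N.
\end{equation}
Indeed, $\dv\eta=\sum c_PP$ and $\dv\phi\eta=a_1\sum c_PQ_1(P)$.

\medskip

\emph{Step 2: arbitrary classes.} Let $\chi\in E_1$ have support $\{Q_1,\ldots,Q_n\}$ and exponents $b_1,\ldots,b_n$. Choose a padding $R_j,R'_j$ for the trivial bundle in $\Sigma\smallsetminus\{Q_1,\ldots,Q_n\}$. Consider the tuple formed by the padding, the points $Q_i$ with exponents $b_i$, and variable points $Q'_i$ with exponents $N-b_i$.

For $Q'_i=Q_i$ this tuple satisfies Lemma \ref{lemma: collision}~(ii). Since $\Sigma^n$ is dense in $X_1^n$, we can choose $Q'_i\in\Sigma$ such that the tuple lies in $U$ and has distinct coordinates. Put
$$\eta=-\sum_i b_ie_{Q'_i}+\sum_j(e_{R'_j}-e_{R_j}).$$
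The coefficients add up to zero modulo $N$, and $\chi+\eta$ is ordinary of weight $n(\chi)+n(\eta)$. Applying \eqref{eq: bound} on $X_2$, we get
$$2g_1-2+n(\chi)+n(\eta)=2\gamma(\chi+\eta)\le2g_2-2+n(\phi\chi)+n(\phi\eta).$$
Together with \eqref{eq: generic weights}, this gives
$$2g_1+n(\chi)\le2g_2+n(\phi\chi)\qquad\text{for all }\chi\in E_1.$$

This inequality shows that $\phi^{-1}$ is bounded. So the opposite inequality holds as well. Taking $\chi=0$ gives $g_1=g_2$, and the proposition follows.
\end{proof}

The first half of the next proof is the argument of MacWilliams' theorem on weight-preserving maps of codes. The second half is an analog, for the modulus $p+1$, of the recovery of the field structure on inertia groups in \cite{Tam03} and \cite{Yan}.

\begin{prop}\label{prop: points}
Let $\phi$ be a bounded Hasse--Witt isomorphism. There are a unique sign $\epsilon=\pm1$ and a unique bijection $P\mapsto P^*$ from the points of $X_1$ to the points of $X_2$, such that $\dv\phi\chi=\epsilon\,(\dv\chi)^*$ for all $\chi\in E_1$.
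\end{prop}

\begin{proof}
By Proposition \ref{prop: weights}, $\phi$ induces a weight-preserving isomorphism between the groups of divisors modulo $N$ of degree zero. Fix a point $P_0$. For $P\ne P_0$ let $u_P$ be the image of $P-P_0$. It has weight two and order $N$.

Let $P\ne Q$ be points different from $P_0$. Then $u_Q$ is not a multiple of $u_P$, so their supports differ. Also $u_P-u_Q$ has weight two. Hence the two supports share exactly one point, and $u_P$ and $u_Q$ have the same coefficient there. Infinitely many distinct two-element sets that meet pairwise have a common point; call it $P_0^*$. Thus $u_P=a(P^*-P_0^*)$ for a unit $a\in\Z/N$ that does not depend on $P$. Consequently $\dv\phi\chi=a\,(\dv\chi)^*$ for all $\chi$. The map $P\mapsto P^*$ is bijective because $\phi$ is, and this identity determines both the map and $a$.

Suppose that $a\ne\pm1$. After replacing $\phi$ by $-\phi$ if necessary, we may represent $a$ by an integer with $2\le a<N/2$. The four exponents
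$$a,\quad a,\quad N+1-2a,\quad p$$
lie in $\{1,\ldots,p\}$ and have sum $2N$. If the first three are placed at one point $Q$ and the fourth at another point $Q'$, then they contribute $(p-1)(Q+Q')$ to the divisor $\sum(b_i-1)Q_i$. Take $r$ such blocks on $X_2$ at distinct points and add a suitable padding. By Lemma \ref{lemma: collision}~(ii), the corresponding open set $U$ is nonempty. So there is an ordinary class $\chi\in E_2$ with these exponents, and $\gamma(\chi)=2g_2+2r$.

Let $c\in\{1,\ldots,p\}$ be the inverse of $a$ modulo $N$. Since $4\le2a<N$, we have $c\ge3$. On each block, the exponents of $\phi^{-1}\chi$ are $1$, $1$, $c-2$ and $N-c$, with sum $N$. Therefore $s(\phi^{-1}\chi)\le r+2g_2+2$. For large $r$ this contradicts the first bound in \eqref{eq: bound}.
\end{proof}

\begin{prop}\label{prop: multiplicative}
In the situation of Proposition \ref{prop: points}, there is a unique group isomorphism
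$$\psi\colon K_1^\times/k_1^\times\to K_2^\times/k_2^\times$$
with $\dv\psi(f)=(\dv f)^*$ for all $f\in K_1^\times$. It induces $\epsilon\phi$ modulo $N$-th powers.
\end{prop}

\begin{proof}
We may assume that $\epsilon=1$. Let $f\in K_1^\times$ have only simple zeros and poles. Then $z=[f]$ is simple and $M_z$ is trivial. The map $\phi$ preserves simple classes, ordinary classes and disjointness of supports. By Proposition \ref{prop: principal}, $M_{\phi z}$ is trivial. In other words,
\begin{equation}\label{eq: lift}
\phi[f]=[f']\quad\text{for some }f'\in K_2^\times\text{ with }\dv f'=(\dv f)^*.
\end{equation}

The functions with only simple zeros and poles generate $K_1^\times$. Indeed, Lemma \ref{lemma: moving}, applied to $\OO(P)$, provides such a function with a zero at $P$ and with all other zeros and poles outside a given finite set. Multiplying by these functions and their inverses removes the multiple zeros and poles of any function. So \eqref{eq: lift} holds for all $f\in K_1^\times$, and we put $\psi(f)=f'$. The same argument for $\phi^{-1}$ gives the inverse of $\psi$.
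\end{proof}

\section{Main result}\label{sec: main}

Throughout this section, $\sigma\colon G^t_{K_1}\to G^t_{K_2}$ is an isomorphism, and $k_1$ is uncountable or of characteristic two. As noted in Section \ref{sec: prelim}, $k_1$ and $k_2$ have the same characteristic $p$. We choose an isomorphism between their subfields with $p^2$ elements and use it to identify the two groups $\mu_N$.

Every finite subextension $K'_1$ of $K_1^t/K_1$ corresponds under $\sigma$ to a finite subextension $K'_2$ of $K_2^t/K_2$. For each such pair $K'=(K'_1,K'_2)$, the map $\chi\mapsto\chi\circ\sigma^{-1}$ is a Hasse--Witt isomorphism
$$\phi_{K'}\colon E(K'_1)\to E(K'_2).$$
These maps commute with restriction, corestriction and conjugation. In terms of Kummer classes, they commute with inclusions of fields, with norms and with the Galois actions.

\begin{lemma}\label{lemma: bounded}
Every $\phi_{K'}$ is bounded.
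\end{lemma}

\begin{proof}
The uncountable case was noted after Definition \ref{defi: bounded}. So let $p=2$ and $N=3$. After renaming, it suffices to treat $\phi=\phi_K$.

We first construct a tower $K_1\subseteq K'_1\subseteq K''_1\subseteq K_1^t$ of finite extensions in which $K''_1/K'_1$ is Galois with group $S_3$. A simple class $z$ of large weight with $M_z\notin\Theta$ is ordinary, so $\gamma(z)>0$. The cubic extension $K'_1$ that it defines therefore has an unramified quadratic extension. In that extension, choose a function $f$ with a simple zero at some point and with neither a zero nor a pole at the conjugate point. Let $\bar f$ be the conjugate of $f$. Adjoining a cube root of $f/\bar f$ gives $K''_1$. Let $\pi_i\colon Y_i\to X_i$ be the cover belonging to $K''_i$, and put $\phi''=\phi_{K''}$.

\medskip

\emph{Claim. For each involution $\alpha\in S_3$ there is a constant $c$ such that $n(\phi''\eta)\le n(\eta)+c$ for all $\eta\in E(K''_1)$ with $\alpha\eta=-\eta$.}

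On the Jacobian of $Y_2$, finitely many translates of $\Theta$ have empty intersection. So there are simple classes $z_1,\ldots,z_m\in E(K''_2)$ of positive weight such that, for every $M$ of degree zero, some $M\otimes M_{z_i}$ lies outside $\Theta$. Let $T$ be a finite $\alpha$-stable set containing their supports.

Every nonzero residue modulo $3$ is $\pm1$, and $\alpha$ exchanges the points where $\dv\phi''\eta$ has coefficient $1$ with those where it has coefficient $-1$. Hence $\phi''\eta=z+w$, where $w$ is supported in $T$ and $z$ is simple with support disjoint from $T$. By \eqref{eq: twist}, some $z+z_i$ is ordinary. Applying \eqref{eq: bound} on $Y_1$, we get
$$n(\phi''\eta)-|T|-2\le2\gamma(z+z_i)\le2g(Y_1)+n(\eta)+n\big(\phi''^{-1}(z_i-w)\big).$$
There are only finitely many possibilities for $z_i-w$. This proves the claim.

\medskip

Let $\alpha\ne\beta$ be involutions in $S_3$ and put $\rho=\alpha\beta$. Let $P$ and $P_0$ be points of $X_1$ outside the branch locus of $\pi_1$, and let $\dv e_P=P-P_0$. As $\rho$ acts freely on the two fibres, we have $\pi_1^*(P-P_0)=(1+\rho+\rho^2)Z$, where $Z$ has degree zero and is supported in these fibres. Choose $\xi\in E(K''_1)$ with $\dv\xi=(1-\rho)Z$. Since $1+\rho+\rho^2\equiv(1-\rho)^2$ modulo $3$,
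$$\pi_1^*e_P=(1-\rho)\xi+u=(1-\beta)\xi+(1-\alpha)\beta\xi+u,$$
where $u$ lies in the finite group of classes of weight zero.

The claim applies to the first two summands on the right, and their weights are bounded independently of $P$. So $\phi''\pi_1^*e_P=\pi_2^*\phi e_P$ has bounded weight. Finally, $n(\phi e_P)$ is at most $n(\pi_2^*\phi e_P)$ plus the number of branch points of $\pi_2$.
\end{proof}

By Section \ref{sec: points}, each pair $K'$ now comes with a sign $\epsilon_{K'}$, a bijection of points, and an isomorphism $\psi_{K'}$.

\begin{lemma}\label{lemma: compatible}
The sign $\epsilon_{K'}$ does not depend on $K'$. If $K''_1/K'_1$ is Galois, then $\psi_{K''}$ extends $\psi_{K'}$.
\end{lemma}

\begin{proof}
Let $K'_1\subseteq K''_1$, and let $\pi_1$ and $\pi_2$ be the corresponding maps of curves. On divisors, the norm is the direct image. So for points $P$ and $Q$ with $\pi_1P\ne\pi_1Q$, we have
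$$\epsilon_{K'}\big((\pi_1P)^*-(\pi_1Q)^*\big)\equiv\epsilon_{K''}\big(\pi_2(P^*)-\pi_2(Q^*)\big)\bmod N.$$
Thus $\pi_2(P^*)$ is one of $(\pi_1P)^*$ and $(\pi_1Q)^*$. Varying $Q$, we find $\pi_2(P^*)=(\pi_1P)^*$. As $N\ge3$, the two signs then agree.

In a Galois cover, the ramification index is the degree divided by the number of points in the fibre. So in that case the bijections preserve ramification indices. They then commute with the inverse image of divisors, and $\psi_{K''}$ extends $\psi_{K'}$.
\end{proof}

Composing our identification of the fields $\F_{p^2}$ with Frobenius replaces every $\phi_{K'}$ by $-\phi_{K'}$. We may therefore assume that all signs are $+1$.

We regard $K_i^\times/k_i^\times$ as the projective space of the $k_i$-vector space $K_i$. For a nonconstant function $f$, let $\ell(f)$ be the line through $1$ and $f$.

\begin{lemma}\label{lemma: lines}
Every $\psi_{K'}$ maps lines onto lines.
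\end{lemma}

\begin{proof}
After renaming, we treat $\psi=\psi_K$. Let $f_1\in K_1$ be nonconstant with only simple zeros and poles, and let $f_2\in K_2$ represent $\psi(f_1)$. Put $K'_i=K_i(y_i)$, where $y_i^N=f_i$. These two fields correspond under $\sigma$, because $\phi_K[f_1]=[f_2]$. By Lemma \ref{lemma: compatible}, $\psi_{K'}(y_1)$ and $y_2$ have the same divisor, so $\psi_{K'}(y_1)=y_2$.

We claim that the functions in $K'_2$ whose polar divisor is bounded by that of $y_2$ form the space $k_2+k_2y_2$. These functions form a space that is stable under $\mu_N$. It is therefore spanned by elements $hy_2^j$ with $h\in K_2$ and $0\le j<N$. At a zero $P$ of $f_2$ we need $Nv_P(h)+j\ge0$. At a pole we need $Nv_P(h)-j\ge-1$. At all other points $h$ must be regular. So $h$ is constant, and it vanishes if $j\ge2$. This proves the claim.

Consequently, for $c\in k_1$, the element $\psi_{K'}(y_1-c)$ is represented by some $y_2-c'$. For $t\in k_1^\times$ we have $f_1-t=\prod_{c^N=t}(y_1-c)$. So $\psi(f_1-t)$ is represented by a monic polynomial of degree $N$ in $y_2$ that lies in $K_2$. Such a polynomial has the form $f_2-t'$. Thus $\psi(\ell(f_1))\subseteq\ell(f_2)$, and equality holds by symmetry.

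If the image of a line $\ell$ is a line, then the same is true for $h\ell$, where $h\in K_1^\times$. It is also true for $\{u^p\mid u\in\ell\}$, because the constant fields are perfect. Every line arises by these two operations from a line $\ell(f)$ with $f$ separating. Finally,
$$\ell(f)=(f-t')\,\ell\Big(\frac{f-t}{f-t'}\Big),$$
and the last fraction has only simple zeros and poles if $t\ne t'$ are not branch values of $f$.
\end{proof}

We use the fundamental theorem of projective geometry in the following form (see, e.g., \cite{Fau}). Let $V_1$ and $V_2$ be vector spaces of dimension at least three, possibly infinite, over fields $k_1$ and $k_2$. Then a bijection $\PP(V_1)\to\PP(V_2)$ that maps lines onto lines is induced by a semilinear bijection $V_1\to V_2$, which is unique up to a factor in $k_2^\times$.

\begin{theo}\label{theo: main}
Let $K_1/k_1$ and $K_2/k_2$ be one-variable function fields over algebraically closed fields of positive characteristic, with $k_1$ uncountable or of characteristic two. Every isomorphism $\sigma\colon G^t_{K_1}\to G^t_{K_2}$ is conjugation by a unique isomorphism $\tau\colon K_1^t\to K_2^t$ with $\tau(K_1)=K_2$.
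\end{theo}

\begin{proof}
Let $K'_1/K_1$ be a finite Galois subextension of $K_1^t/K_1$. By Lemma \ref{lemma: lines}, $\psi_{K'}$ is induced by a unique semilinear bijection $\tau_{K'}\colon K'_1\to K'_2$ with $\tau_{K'}(1)=1$. For nonzero $h\in K'_1$, the semilinear maps $u\mapsto\tau_{K'}(hu)$ and $u\mapsto\tau_{K'}(h)\tau_{K'}(u)$ induce the same map of projective spaces and agree at $1$. So they are equal, and $\tau_{K'}$ is an isomorphism of fields. By Lemma \ref{lemma: compatible} and uniqueness, the $\tau_{K'}$ are compatible with inclusions. They define an isomorphism $\tau\colon K_1^t\to K_2^t$ with $\tau(K_1)=K_2$.

Let $\rho\in G^t_{K_1}$. From $\phi_{K'}\rho=\sigma(\rho)\phi_{K'}$ we get $(\rho P)^*=\sigma(\rho)P^*$ for all points $P$ of the curve of $K'_1$. Hence $\psi_{K'}\rho=\sigma(\rho)\psi_{K'}$. By uniqueness again, $\tau\rho=\sigma(\rho)\tau$. This proves existence.

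For uniqueness, let $\upsilon$ be an automorphism of $K_1^t$ that commutes with $G^t_{K_1}$. Then $\upsilon$ preserves every field between $K_1$ and $K_1^t$. It also preserves $k_1$, since $k_1^\times$ is the largest divisible subgroup of $K_1^\times$. Let $K'_1$ be a finite subextension. Then $\upsilon$ permutes the points of the curve of $K'_1$ and preserves the branch locus of each Kummer extension of $K'_1$ of degree $N$. Every set of two points is such a branch locus, so $\upsilon$ fixes all points. Hence $\upsilon$ acts trivially on $K_1'^\times/k_1^\times$. Being semilinear and fixing $1$, it is the identity on $K'_1$.
\end{proof}

Every automorphism of $K$ preserves $k$ and extends to $K^t$. So we obtain:

\begin{cor}
If $k$ is uncountable or $p=2$, then $\Aut(K)\to\Out(G_K^t)$ is an isomorphism. \qed
\end{cor}

\begin{rem}
The function $\gamma$ on $E(K)$ depends only on the maximal metabelian quotient of $G_K^t$. For uncountable $k$, the construction of $\tau_K$ used only $K$ and its cyclic extensions of degree $N$. In that case, the field $K$ is therefore already determined by the maximal quotient of $G_K^t$ that is solvable of derived length at most three.
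\end{rem}

Next, let $k_0$ be a perfect field with algebraic closure $k$. Let $K_0$ be the function field of a geometrically connected smooth curve over $k_0$, and put $K=K_0k$. Then $G_K^t$ is a normal subgroup of $\Gal(K^t/K_0)$, which we call the \emph{geometric subgroup}.

\begin{cor}\label{cor: arithmetic}
Consider two such fields $K_{0,1}$ and $K_{0,2}$, where the constant field of the first is uncountable or has characteristic two. Let $\sigma\colon\Gal(K_1^t/K_{0,1})\to\Gal(K_2^t/K_{0,2})$ be an isomorphism that identifies the geometric subgroups. Then $\sigma$ is conjugation by a unique isomorphism $\tau\colon K_1^t\to K_2^t$, and $\tau(K_{0,1})=K_{0,2}$.
\end{cor}

\begin{proof}
Let $\tau$ induce the restriction of $\sigma$ to $G^t_{K_1}$. For $\rho\in\Gal(K_1^t/K_{0,1})$, the isomorphism $\sigma(\rho)^{-1}\tau\rho$ induces the same restriction. By Theorem \ref{theo: main} it equals $\tau$. So $\tau$ induces $\sigma$, and it identifies the fixed fields.
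\end{proof}

We return to differential equations. In characteristic $p$, the role of differential modules is played by stratified bundles, that is, vector bundles with an action of all differential operators. Let $\RS(K)$ be the direct limit, over the dense open subsets $U$ of $X$, of the categories of regular singular stratified bundles on $U$. Its tannakian group is the differential Galois group of the family of all regular singular equations over $K$.

\begin{cor}\label{cor: differential}
Let $K_1$ and $K_2$ be one-variable function fields over $k$, where $k$ is uncountable or $p=2$. If the tannakian categories $\RS(K_1)$ and $\RS(K_2)$ are equivalent, then $K_1$ and $K_2$ are isomorphic as fields.
\end{cor}

\begin{proof}
By Kindler's theorem (\cite[Thm.~1.1 and Cor.~1.2]{Kin}), a stratified bundle on $U$ is regular singular with finite monodromy if and only if a finite tame cover trivializes it. These bundles form the category of continuous finite-dimensional $k$-representations of the tame fundamental group of $U$. So the objects of $\RS(K)$ with finite monodromy form the category $\Rep_k(G_K^t)$. A tensor equivalence preserves finiteness of monodromy. It therefore gives $G^t_{K_1}\cong G^t_{K_2}$, and Theorem \ref{theo: main} applies.
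\end{proof}

\subsection{Open Questions}\label{subsec: open}

We do not know whether Theorem \ref{theo: main} holds for countable $k$ of odd characteristic, for instance for $k=\overline{\F}_3$. The only missing step is Lemma \ref{lemma: bounded}. Its proof for $p=2$ uses that every nonzero exponent is $\pm1$ modulo $p+1$, and this fails for odd $p$. It would also be interesting to describe all open homomorphisms $G^t_{K_1}\to G^t_{K_2}$.

\end{document}
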